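\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title{Ergodic components of positive volume in steady Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold suggested in 1965 that the streamlines of Beltrami fields can be chaotic, and H\'enon's computations indicated that a single streamline can fill a set of positive volume. We prove that this happens in Euclidean space.
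\begin{enumerate}[(1)]
\item There is a Beltrami field on $\R^3$ that is ergodic outside a set of arbitrarily small volume.
\item The same holds in an open ball, where the flow can moreover have positive entropy with respect to volume.
\item Every aperiodic ergodic probability-preserving flow is isomorphic to the flow of a Beltrami field on $\R^3$, restricted to an invariant set of volume one.
\end{enumerate}
The proofs carry over to fluid flows the method by which Mart\'i-Pete, Rempe and Waterman prescribed the orbits of wandering sets of entire functions.
\end{abstract}

\maketitle

\section{Introduction}

A steady flow of an ideal incompressible fluid is a vector field $u$ satisfying the Euler equations $(u\cdot\nabla)u=-\nabla p$, $\dv u=0$. Its trajectories are called \emph{streamlines}. Arnold~\cite{A} observed that an analytic steady flow in three dimensions has a non-constant first integral, unless
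\begin{equation}\label{eq:beltrami}
\curl u=\lambda u
\end{equation}
for some constant $\lambda$. We fix $\lambda\neq0$ throughout and call the solutions of~\eqref{eq:beltrami} \emph{Beltrami fields}. They are real-analytic, preserve volume, and solve the Euler equations with $p=-|u|^2/2$.

Arnold expected their streamlines to be as complicated as the orbits of celestial mechanics. H\'enon~\cite{H} tested this numerically on the ABC fields, and found streamlines that appear to fill three-dimensional regions; see also~\cite{D} and~\cite[Chapter~II]{AK}. In measure-theoretic terms, the problem raised by these works is the following.

\begin{question}[Chaotic streamlines of positive volume]\label{qu:main}
Can a Beltrami field in Euclidean space have an invariant set of positive volume on which its flow is ergodic? Can the flow have positive entropy with respect to volume?
\end{question}

If one may choose the Riemannian metric, the answer is yes. Reeb fields are Beltrami fields for adapted metrics~\cite{EG}, and they include geodesic flows of hyperbolic surfaces. For the Euclidean metric, Enciso and Peralta-Salas constructed Beltrami fields on $\R^3$ with periodic streamlines~\cite{EP1} and invariant tori~\cite{EP2} of any knot type. With Romaniega, they showed that a Gaussian random Beltrami field almost surely has horseshoes~\cite{EPR}. Berger, Florio and Peralta-Salas~\cite{BFP} obtained homoclinic tangencies, and fields whose rescaled return maps approximate every area-preserving diffeomorphism of the disc.

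These results do not answer Question~\ref{qu:main}. A horseshoe of an analytic flow has volume zero, as does each invariant torus, and ergodicity need not survive approximation. To our knowledge, no Euclidean Beltrami field was known to have an ergodic component of positive volume. We show that such a component can take up nearly all of space.

\begin{thm}[Large ergodic components]\label{thm:main}
Let $D$ be $\R^3$ or an open ball, let $\eps>0$, and let $T$ be an ergodic automorphism of a non-atomic standard probability space. Then there are a Beltrami field $u$ on $D$ and a Borel set $\Omega\subseteq D$ such that
\begin{enumerate}[(i)]
\item every streamline through $\Omega$ exists for all time and stays in $\Omega$;
\item $\vol(D\setminus\Omega)<\eps$;
\item the flow on $(\Omega,\vol)$ is isomorphic to a special flow over $T$, and in particular is ergodic.
\end{enumerate}
\end{thm}

Both parts of Question~\ref{qu:main} therefore have positive answers.

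\begin{cor}[Space-filling streamlines and positive entropy]\label{cor:main}
For every $\eps>0$, some Beltrami field on $\R^3$ has a streamline whose closure omits a set of volume less than $\eps$. Some Beltrami field on the unit ball is ergodic, with positive entropy, on an invariant set that omits a set of volume less than $\eps$.
\end{cor}

If $\Omega$ is not required to be large, we can also prescribe the speed at which the streamlines are traversed.

\begin{thm}[Realisation of ergodic flows]\label{thm:flows}
Every aperiodic ergodic measure-preserving flow on a standard probability space is isomorphic to the flow of a Beltrami field $u$ on $\R^3$, restricted to an invariant set of volume one. The field $u$ can be chosen arbitrarily close, on any given compact set, to any given Beltrami field on $\R^3$.
\end{thm}

For example, a steady Euler flow in $\R^3$ can be a Bernoulli flow on a set of positive volume.

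Our strategy comes from the counterexample to Eremenko's conjecture by Mart\'i-Pete, Rempe and Waterman~\cite{MRW}, which builds on work of Eremenko and Lyubich~\cite{EL}. There an entire function is fixed, up to small errors, on larger and larger sets. At every stage, the orbit of interest is made to leave the part of the plane already dealt with. An approximation theorem then dictates its future, and in particular can send it back. We do the same with a set of streamlines of positive volume.

The order in which streamlines are sent back is given by cutting and stacking, as in the smooth models of Arnoux, Ornstein and Weiss~\cite{AOW}. The use of Runge's theorem for Beltrami fields is due to Enciso and Peralta-Salas~\cite{EP1,EP2}. Holomorphic symplectic maps with almost all orbits recurrent were obtained by Forn{\ae}ss and Sibony~\cite{FS}.

The main new difficulty is that, by unique continuation, the outgoing flow cannot be attached exactly to a pipe of our choice. We divide it among about $s^{-2}$ pipes of width about $s$, and solve~\eqref{eq:beltrami} only to high order along the axis of each. The error is then a high power of $s$, and can be removed without pushing the streamlines out of their pipes.

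\subsection*{Further questions}
Our method gives no bound on the growth of $u$ at infinity or at the boundary of the ball, and imposes no boundary condition. In particular, it does not reach the compact setting in which Arnold and H\'enon worked.

\begin{question}
Can a bounded Beltrami field on $\R^3$, or a Beltrami field on a flat torus, have an ergodic component of positive volume?
\end{question}

We also have no control between the pipes, where invariant tori may appear. This accounts for the exceptional set in Theorem~\ref{thm:main}.

\begin{question}
Is there a Beltrami field with a streamline that is dense in $\R^3$?
\end{question}

\subsection*{Notation}
We write $\varphi_u^t$ for the local flow of $u$, and $\Pi$ for the plane $\{x_3=0\}$. On a surface with unit normal $n$, the \emph{flux} of $u$ is the measure $\nu_u=|u\cdot n|\,\mathrm{d}A$. All sets and maps are Borel, and we discard null sets when convenient.

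\subsection*{Structure of the paper}
Section~\ref{sec:prelim} contains the facts about approximation that we need. In Section~\ref{sec:scaffolding} we state the result on pipes and describe the objects to be constructed inductively. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Section~\ref{sec:times} modifies the construction to obtain Theorem~\ref{thm:flows}. The pipes are built in Section~\ref{sec:pipes}.

\section{Preliminary results on approximation}\label{sec:prelim}

We use the following case of the Lax--Malgrange theorem; see~\cite[Section~3.10]{N}.

\begin{thm}[Runge's theorem for the Helmholtz equation]\label{thm:runge}
Let $L\subseteq\R^3$ be compact with connected complement, and let $\Delta w+\lambda^2w=0$ near $L$. Then $w$ can be approximated uniformly on $L$, together with any finite number of derivatives, by solutions of the same equation on $\R^3$.
\end{thm}

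We pass from the Helmholtz equation to~\eqref{eq:beltrami} by the device of Enciso and Peralta-Salas~\cite{EP2}.

\begin{lem}[Correcting approximate solutions]\label{lem:correct}
Let $L$ be a compact subset of a ball of radius $R$, with connected complement, and let $0<s<1$. Let $W$ be a smooth field on the $s$-neighbourhood $N$ of $L$, and set $e=\curl W-\lambda W$. For every $\delta>0$, there is a Beltrami field $u$ on $\R^3$ with
\[
\|u-W\|_{C^1(L)}\leq Cs^{-3}\|e\|_{C^5(N)}+\delta,
\]
where $C$ depends only on $R$ and $\lambda$.
\end{lem}

\begin{proof}
Since $\dv e=-\lambda\dv W$, we have
\[
f:=(\Delta+\lambda^2)W=-\lambda^{-1}\nabla\dv e-\curl e-\lambda e .
\]
Choose a cut-off function $\chi$ supported in $N$ and equal to $1$ near $L$, with $\|\chi\|_{C^3}\leq Cs^{-3}$. The fundamental solution $G=-\cos(\lambda|x|)/(4\pi|x|)$ of $\Delta+\lambda^2$ is locally integrable. So $w=W-G*(\chi f)$ solves the Helmholtz equation near $L$, and
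\[
\|w-W\|_{C^3(L)}\leq Cs^{-3}\|e\|_{C^5(N)}.
\]

Approximate $w$ in $C^3(L)$ by a global solution $\tilde w$, and set $u=Q\tilde w$, where $Q=(2\lambda^2)^{-1}\curl(\curl+\lambda)$. Then
\[
2\lambda^2(\curl-\lambda)u=\curl(\nabla\dv-\Delta-\lambda^2)\tilde w=0 .
\]
The estimate follows because $QW-W=(2\lambda^2)^{-1}(2\lambda e+\curl e)$.
\end{proof}

Now let $K$ be a finite union of disjoint closed balls, and let $v$ be a Beltrami field near $K$. A \emph{passage} through $K$ is a compact piece of streamline that enters $K$ transversally at its initial point, leaves transversally at its final point, and otherwise lies in $\interior K$. Distinct passages are disjoint. The flux of a set of passages is the flux of its entry points.

We use three standard facts:
\begin{itemize}
\item holonomy maps between transversal surfaces preserve flux;
\item the volume swept out by a set of passages is the integral of their duration with respect to flux;
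\item by Sard's theorem, the points of a transversal whose streamlines touch a given sphere tangentially have flux zero.
\end{itemize}

An arc of streamline of duration $r$ is parametrised by $t\mapsto\varphi^{rt}_v(x)$, $t\in[0,1]$. Two arcs are \emph{$\eta$-close} if both their durations and their parametrisations differ by less than $\eta$. A \emph{marked passage} is a passage with finitely many chosen transversal crossings of $\Pi$. These divide it into arcs, and two marked passages are $\eta$-close if corresponding arcs are. For $Y\subseteq\Pi$, let $S(v,K,Y)$ be the union of the passages that cross $\Pi$ transversally at a point of $Y$.

\begin{lem}[Persistence of passages]\label{lem:persist}
Let $\eta>0$, and let $u$ be a Beltrami field sufficiently close to $v$ in $C^1(K)$.
\begin{enumerate}[(a)]
\item Let $E$ be a given set of marked passages of $v$, each with $h\geq0$ marks. Outside a set of flux less than $\eta$, the entry point of a passage in $E$ is the entry point of an $\eta$-close marked passage of $u$. The exit point of the latter is the exit point of some member of $E$, and its $i$-th mark is the $i$-th mark of some member of $E$, for each $i$.
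\item Let $Y\subseteq\Pi\cap K$ be given. If $\area(Y\setminus Y')$ is sufficiently small, then
\[
\vol\bigl(S(v,K,Y)\setminus S(u,K,Y')\bigr)<\eta .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that maps $Z_j$, from a finite measure space to a compact piece of surface, converge almost everywhere to $Z$. Suppose also that their distributions have uniformly bounded densities with respect to area. Then, for every Borel set $A$,
\begin{equation}\label{eq:lusin}
1_A(Z_j)\to1_A(Z)\quad\text{in measure},
\end{equation}
as one sees by approximating $1_A$ in $L^1$ by continuous functions.

By transversality, the exit point and the marks are locally given by diffeomorphisms of the entry point. These maps, and the corresponding times, depend continuously on the field. After discarding a set of small flux, we need only finitely many of these local maps, each on a compact set. Now (a) follows from~\eqref{eq:lusin}. For (b), argue in the same way with the local submersions that take a point of a passage to its crossing with $\Pi$.
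\end{proof}

\section{Scaffolding}\label{sec:scaffolding}

All auxiliary balls in the construction will carry positive multiples of the Beltrami field
\[
u_*(x)=(0,\sin\lambda x_1,\cos\lambda x_1).
\]
Its streamlines are straight lines, traversed at unit speed. Almost every point of a ball therefore lies on a passage, and the flux through the ball becomes as large as we like when $u_*$ is multiplied by a large constant.

Balls are joined to each other, and to themselves, by the next result. We prove it in Section~\ref{sec:pipes}.

\begin{prop}[Connecting exits to entries]\label{prop:pipes}
Let $K$ be a finite union of disjoint closed balls, let $U$ be an open ball with $\partial U\cap K=\emptyset$, and let $v$ be a Beltrami field near $K$. Let $A_1^\pm,\dots,A_n^\pm\subseteq\partial K$ be pairwise disjoint sets with $\nu_v(A_i^+)=\nu_v(A_i^-)$. Suppose that $v$ points strictly out of $K$ on each $A_i^+$, and strictly into $K$ on each $A_i^-$.

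For every $\eps>0$, there is a Beltrami field $u$ on $\R^3$ with $\|u-v\|_{C^1(K)}<\eps$ and the following property. For each $i$ and all points of $A_i^+$ outside a set of flux less than $\eps$, the streamline of $u$ leaves $K$ transversally at that point and first returns to $K$, transversally, at a point of $A_i^-$. It does so in time less than $\eps$, and stays in $U$ meanwhile if $A_i^+\cup A_i^-\subseteq U$.
\end{prop}

From now on, $T$ is an ergodic automorphism of a non-atomic standard measure space $(X,\mu)$ with $\mu(X)<\infty$. A \emph{tower} consists of disjoint sets $A,TA,\dots,T^{h-1}A$, its \emph{levels}. The first level is the \emph{base} and the last is the \emph{top}. The sets $\{b,\dots,T^{h-1}b\}$, for $b\in A$, are its \emph{columns}.

\begin{dfn}[Models]
A \emph{model} $M$ consists of a closed ball $K$ centred at $0$, a Beltrami field $u$ near $K$, finitely many disjoint towers with union $X_M\subseteq X$, and an injection $\Phi\colon X_M\to\Pi\cap\interior K$. We require that
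\begin{enumerate}[(i)]
\item $\Phi$ carries $\mu|_{X_M}$ to the restriction of $\nu_u$ to $Y:=\Phi(X_M)$;
\item the points of each column are mapped, in order, to the marks of a marked passage through $K$;
\item different columns give different passages.
\end{enumerate}
\end{dfn}

Let $X_M^\circ$ be $X_M$ with the tops removed. For $x\in X_M^\circ$, let $\Gamma(x)$ be the arc of the passage from $\Phi(x)$ to $\Phi(Tx)$, and let $r(x)$ be its duration. By definition,
\begin{equation}\label{eq:first}
\Gamma(x)\text{ meets }Y\text{ only at its end points.}
\end{equation}

The essential point is that the streamlines of a model leave $K$ in both directions. Their continuation has not yet been decided.

\section{Large ergodic components}\label{sec:main}

Theorem~\ref{thm:main} is obtained by repeated use of the following step. Primed symbols refer to the model $M'$.

\begin{prop}\label{prop:step}
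Let $M$ be a model, $\PP$ a finite partition of $X$, and $\eta>0$. Let $K'$ be a closed ball centred at $0$ and larger than $K$. Then there is a model $M'$ with ball $K'$ such that
\begin{enumerate}[(a)]
\item $\|u'-u\|_{C^1(K)}<\eta$;
\item $\mu(X\setminus X_{M'}^\circ)<\eta$;
\item $K\cap\Phi'(P\cap X_{M'})\subseteq\Phi(P\cap X_M)$ for all $P\in\PP$;
\item if $x\in X_M^\circ\cap X_{M'}^\circ$, then $\Gamma'(x)$ and $\Gamma(x)$ are $\eta$-close;
\item $\area(Y\setminus Y')<\eta$;
\item $\vol\bigl((K'\setminus K)\setminus S(u',K',Y')\bigr)<\eta$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}, using Proposition~\ref{prop:step}]
We may assume that $D$ is centred at $0$. Exhaust $D$ by concentric closed balls $K_0\subset K_1\subset\cdots$ with $\vol K_0<\eps/2$. Choose finite partitions $\PP_j$ of $X$, each refining the previous one, that together separate points. Let $M_0$ be the model with ball $K_0$, field $u_*$ and no towers. Obtain $M_{j+1}$ from $M_j$ by applying the proposition with $\PP_j$, $K_{j+1}$ and a number $\eta_j\leq2^{-j-3}\eps$.

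Once $M_j$ is known, for $j\geq 1$, Lemma~\ref{lem:persist}(b) gives $\zeta_j>0$ such that
\begin{equation}\label{eq:keep}
\vol\bigl(S(u_j,K_j,Y_j)\setminus S(u,K_j,Y)\bigr)<\eta_{j-1}
\end{equation}
whenever $\|u-u_j\|_{C^1(K_j)}<\zeta_j$ and $\area(Y_j\setminus Y)<\zeta_j$. Set $\zeta_0=1$. We choose the numbers $\eta_i$ so small that, for all $j$,
\[
\sum_{i\geq j}\eta_i<\min\bigl\{\zeta_j,\dist(K_j,\R^3\setminus D)\bigr\}.
\]

\emph{The limit.} By (a), the fields $u_j$ converge locally in $C^1$ to a Beltrami field $u$ on $D$. By (b) and the Borel--Cantelli lemma, almost every $x$ belongs to $X_{M_j}^\circ$ for all large $j$. By (d), the arcs $\Gamma_j(x)$ then converge, within a compact subset of $D$, to an arc $\Gamma(x)$ of a streamline of $u$. Writing $\Phi=\lim\Phi_j$ and $r=\lim r_j$, we obtain
\begin{equation}\label{eq:conj}
\varphi_u^{r(x)}(\Phi(x))=\Phi(Tx)\quad\text{for almost every }x.
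\end{equation}

Let $P\in\PP_i$, and set $Y_j(P)=\Phi_j(P\cap X_{M_j})$. By (c), we have $Y_{j+1}(P)\cap K_j\subseteq Y_j(P)$ for $j\geq i$. So the indicator functions of these sets converge pointwise, to that of a set $Y(P)$. Let $Y$ be the corresponding limit of the sets $Y_j$. By (c) and (e),
\begin{equation}\label{eq:Y}
Y\cap K_j\subseteq Y_j\qquad\text{and}\qquad\area(Y_j\setminus Y)<\zeta_j .
\end{equation}

The map $\Phi_j$ carries $\mu|_{P\cap X_{M_j}}$ to $\nu_{u_j}|_{Y_j(P)}$. Integrating continuous functions with compact support in $D$ and letting $j\to\infty$, we see that $\Phi$ carries $\mu|_P$ to $\nu_u|_{Y(P)}$. The sets $Y(P)$, for $P\in\PP_i$, are disjoint, and the partitions separate points. Hence $\Phi$ is injective almost everywhere, and is an isomorphism from $(X,\mu)$ to $(Y,\nu_u)$. Since $Tx\neq x$ almost everywhere, \eqref{eq:conj} gives $r>0$.

\emph{First returns.} Let $Y^*$ be the part of $Y$ where $u$ is transversal to $\Pi$; it has full flux in $Y$. We claim that, for almost every $x$, the arc $\Gamma(x)$ meets $Y^*$ at no time strictly between $0$ and $r(x)$.

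Suppose not. Countably many local holonomy maps account for all transversal returns to $\Pi$. So there are a set $A\subseteq X$ of positive measure, a number $\delta>0$ and a holonomy map $H$ of $u$, defined near a compact set containing $\Phi(A)$, with the following property. For $x\in A$, the point $H(\Phi(x))$ lies in $Y^*$ and is reached at a time between $\delta$ and $r(x)-\delta$. By Egorov's theorem, we may assume that $\Phi_j\to\Phi$ and $r_j\to r$ uniformly on $A$.

The corresponding holonomy maps $H_j$ of $u_j$ converge to $H$ in $C^1$. So $Z_j=H_j\circ\Phi_j$ converges to $H\circ\Phi$ on $A$, and the distributions of the $Z_j$ have uniformly bounded densities. By~\eqref{eq:lusin} and~\eqref{eq:Y}, for large $j$ there is $x\in A$ with $Z_j(x)\in Y\cap K_j\subseteq Y_j$. This point is reached at a time strictly between $0$ and $r_j(x)$, which contradicts~\eqref{eq:first}.

\emph{Conclusion.} Restrict to an invariant subset of $X$ of full measure on which all of the above holds, $\Phi$ takes values in $Y^*$, and both the forward and the backward sums of $r$ along orbits diverge. By the claim, the map
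\[
(x,t)\mapsto\varphi_u^t(\Phi(x)),\qquad 0\leq t<r(x),
\]
is injective. It carries $\mu\times\mathrm{d}t$ to volume. By~\eqref{eq:conj}, it conjugates the special flow over $T$ with roof $r$ to the flow of $u$ on its image $\Omega$. This proves (i) and (iii).

Up to a null set, $\Omega$ contains each $S(u,K_j,Y)$. By (f), \eqref{eq:keep} and~\eqref{eq:Y}, it therefore omits less than $2\eta_j$ of the volume of $K_{j+1}\setminus K_j$. Hence $\vol(D\setminus\Omega)<\eps/2+\sum_j2\eta_j\leq\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By ergodicity, almost every streamline in $\Omega$ is dense in the support of $\vol|_\Omega$. This gives the first claim. For the second, let $D$ be the unit ball and $T$ a Bernoulli shift. By Abramov's formula~\cite{Ab}, the entropy of the flow with respect to normalised volume on $\Omega$ is $h(T)/\vol(\Omega)>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
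We proceed in five steps.

\emph{Step 1: placing the missing points.} Choose a closed ball $K^*\subseteq\interior K'\setminus K$, centred on $\Pi$, of volume less than $\eta/4$. Equip it with a multiple of $u_*$ whose flux through $K^*\cap\Pi$ exceeds $\mu(X)$. Regard $X\setminus X_M$ as a tower of height one. Extend $\Phi$ to it by a measure-preserving injection into the set of transversal points of $\Pi\cap\interior K^*$.

Now $X$ is a finite union of towers, which we call \emph{old}. Their columns correspond to distinct marked passages through $K\cup K^*$.

\emph{Step 2: new towers.} Choose a set $B$ with $0<\mu(B)<\eta/4$, contained in the union of the old bases. The first-return towers over $B$ cover $X$, and each of their columns is a concatenation of whole old columns. Subdivide them into countably many towers such that
\begin{itemize}
\item each level lies in one element of $\PP$ and in one old level;
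\item on each level contained in an old base, the associated marked passages are $\eta/2$-close to one another.
\end{itemize}
Keep finitely many of these towers, covering all of $X$ except a set of measure less than $\eta/4$. Call their bases $A_1,\dots,A_m$.

The tower over $A_a$ runs through a sequence of old columns. It thus determines a \emph{chain} $E_{a,1},\dots,E_{a,k_a}$ of sets of marked passages, each of flux $\mu(A_a)$. All these sets are disjoint.

\emph{Step 3: filling the shell.} Choose finitely many disjoint closed balls in $\interior K'\setminus(K\cup K^*)$ that cover all of this set except for volume less than $\eta/4$. Equip them with $u_*$. Divide the passages through these balls into sets of flux $\mu(A_1)$, leaving a remainder of smaller flux. By first splitting the tower over $A_1$, we can make $\mu(A_1)$ so small that the remainder sweeps out volume less than $\eta/4$. Append these sets, without marks, to the first chain.

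\emph{Step 4: connecting.} Take one more closed ball $K^\infty$, disjoint from $K'$, and equip it with a large multiple of $u_*$. On its boundary choose disjoint sets $F_a^+$ of exit points and $F_a^-$ of entry points, each of flux $\mu(A_a)$.

Let $\tilde K$ be the union of $K$, $K^*$, $K^\infty$ and the balls from Step~3. Let $v$ be the field near $\tilde K$ that equals $u$ near $K$ and the chosen multiple of $u_*$ near each other ball. Apply Proposition~\ref{prop:pipes} to $\tilde K$ and $v$, with $U=\interior K'$ and a very small error. For each chain, we connect
\begin{itemize}
\item $F_a^+$ to the entry points of its first member;
\item the exit points of each member to the entry points of the next;
\item the exit points of its last member to $F_a^-$.
\end{itemize}
Let $u'$ be the resulting field. It satisfies (a).

Follow a streamline of $u'$ from a point of $F_a^+$ until it first returns to $K^\infty$. Call it \emph{good} if
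\begin{itemize}
\item it makes the above connections in order, as described in Proposition~\ref{prop:pipes};
\item each of its passages through $\tilde K\setminus K^\infty$ satisfies the conclusion of Lemma~\ref{lem:persist}(a) for the relevant member of the chain, with closeness at most $\eta/2$;
\item it does not touch $\partial K'$ tangentially.
\end{itemize}
There are finitely many connections and passages in the chain. Each is given by an injective map that preserves $\nu_{u'}$, and each fails only on a set of arbitrarily small flux. Hence the flux of the good streamlines from $F_a^+$ is as close to $\mu(A_a)$ as we wish.

\emph{Step 5: the new model.} Choose a set $A_a'\subseteq A_a$, of measure as close to $\mu(A_a)$ as we wish, and a measure-preserving injection of $A_a'$ into the set of good streamlines from $F_a^+$. The towers of $M'$ are those over the sets $A_a'$. For $b\in A_a'$, let $\Phi'(T^ib)$ be the $(i+1)$-st mark on the streamline assigned to $b$. By construction,
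\begin{equation}\label{eq:levels}
\Phi'(T^iA_a')\subseteq\Phi(T^iA_a).
\end{equation}
So $\Phi'$ is injective, and it preserves measure because holonomy preserves flux.

A good streamline starts and ends outside $K'$. It lies in $\interior K'$ from the first member of its chain to the last. So it contains a passage through $K'$ that carries all its marks. Distinct good streamlines are disjoint, and therefore $M'$ is a model.

The new tops have measure at most $\mu(B)$, which gives (b) if the errors in Steps~4 and~5 are small. Property (c) follows from~\eqref{eq:levels} and $K^*\cap K=\emptyset$. For $x$ as in (d), the arc $\Gamma'(x)$ is $\eta/2$-close to $\Gamma(\tilde x)$ for some $\tilde x$ in the same new level as $x$. So (d) follows from Step~2.

The streamlines assigned to $A_1'$ pass through all but an arbitrarily small flux of the sets from Step~3, with nearly unchanged durations. They therefore sweep out all but $\eta/4$ of the corresponding volume, which gives (f).

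Finally, \eqref{eq:levels} shows that
\[
\nu_{u'}(Y\cap Y')\geq\mu(X_M\cap X_{M'})\geq\nu_u(Y)-\eta .
\]
By (a), it follows that $\nu_u(Y\setminus Y')\leq\eta\,(1+\area(K\cap\Pi))$. The density of $\nu_u$ is positive on $Y$. So (e) also holds if we carry out the construction with a sufficiently small number in place of $\eta$.
\end{proof}

\section{Prescribing the return times}\label{sec:times}

We now prove Theorem~\ref{thm:flows}. By Ambrose's theorem~\cite{Am}, the given flow is isomorphic to a special flow over an ergodic system $(X,\mu,T)$, with a roof function $\rho\geq2c$ for some constant $c>0$. Here $\int\rho\,\mathrm{d}\mu=1$, and $\mu$ is non-atomic because the flow is aperiodic.

Consider a column of a model, with base point $b$ and height $h$, and set $R(b)=\sum_{i<h}\rho(T^ib)$. On its passage, let $t^-(b)$ be the time from the entry point to $\Phi(b)$, and $t^+(b)$ the time from $\Phi(b)$ to the exit point. We call the model \emph{timed} if, for all columns,
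\begin{equation}\label{eq:timed}
t^-(b)<c\qquad\text{and}\qquad t^+(b)<R(b)-c .
\end{equation}
Define $g\colon X_M\to\R$ by $g(T^ib)=\sum_{l<i}(r-\rho)(T^lb)$, for $0\leq i<h$. Then
\begin{equation}\label{eq:cob}
r-\rho=g\circ T-g\quad\text{on }X_M^\circ .
\end{equation}

\begin{prop}\label{prop:timed}
Let $M$ be a timed model, $\PP$ a finite partition of $X$, and $\eta>0$. Then there is a timed model $M'$, with $K'$ as large as we wish, that satisfies (a)--(e) of Proposition~\ref{prop:step} and $|g'-g|<\eta$ on $X_M\cap X_{M'}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:flows}, using Proposition~\ref{prop:timed}]
Start from the model with no towers whose field is the given Beltrami field, and whose ball contains the given compact set. Repeat the proof of Theorem~\ref{thm:main} with $D=\R^3$, using Proposition~\ref{prop:timed} and balls that exhaust $\R^3$. Property (f) was used there only to estimate $\vol(D\setminus\Omega)$. So we obtain a Beltrami field, as close to the given one as required, whose flow on an invariant set $\Omega$ is isomorphic to the special flow over $T$ with roof $r$.

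The functions $g_j$ converge almost everywhere to a finite function $g$. By~\eqref{eq:cob}, we have $r-\rho=g\circ T-g$. Special flows with cohomologous roof functions are isomorphic, by a map that preserves $\mu\times\mathrm{d}t$. Hence the flow on $\Omega$ is isomorphic to the given one, and $\vol(\Omega)=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:timed}]
We make three changes to the proof of Proposition~\ref{prop:step}, and choose $K'$ only after Step~3.

In Step~1, take the multiple of $u_*$ so large that all passages through $K^*$ last less than $c$. The columns of height one then satisfy~\eqref{eq:timed}, with $g=0$.

In Step~2, first discard new columns of small total measure. We can thus assume that their heights are at most some number $H$, and that~\eqref{eq:timed} holds with a fixed margin $\gamma>0$ for all old columns that they contain. Let $\tau>0$ be small. Subdivide so that the marked passages in each $E_{a,i}$ are $\tau$-close to one another, and so that $\rho$ varies by less than $\tau$ on each level.

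Step~3 is replaced by the following. For consecutive members $E_{a,i}$ and $E_{a,i+1}$ of a chain, pick old columns belonging to them, with base points $b$ and $\tilde b$. By~\eqref{eq:timed},
\[
d:=R(b)-t^+(b)-t^-(\tilde b)>0 .
\]
Take a new ball of radius $l$, disjoint from the previous ones, with the field $(2l/d)u_*$. Its passages of duration between $d-\tau$ and $d$ are the chords sufficiently near the centre, and their flux tends to infinity with $l$. For large $l$, we can therefore choose a set of such passages of flux $\mu(A_a)$. Insert it, without marks, between $E_{a,i}$ and $E_{a,i+1}$.

Choose $K'$ to contain all these balls in its interior. Carry out Steps~4 and~5 with all errors, including the durations of the connections, less than $\tau$. Properties (a)--(e) follow as before.

Consider an old column contained in a column of $M'$, and let $b$ be its base point. If another old column follows it, then the time from $\Phi'(b)$ to the image of the next base point is $R(b)+O(H\tau)$. Summing over at most $H$ old columns gives $g'=g+O(H^2\tau)$. Likewise, the inequalities~\eqref{eq:timed} hold for $M'$ with margin $\gamma-O(H^2\tau)$. The implied constants are absolute, so it suffices to take $\tau$ small.
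\end{proof}

\section{Proof of Proposition~\ref{prop:pipes}}\label{sec:pipes}

We first construct approximate solutions along a curve. Let $\gamma$ be a smooth embedded arc, with arc length $\ell$ and unit tangent $\mathbf t$. Write nearby points as $\gamma(\ell)+y$ with $y\perp\mathbf t(\ell)$.

Let $w(\ell)>0$, and let $\Sigma(\ell)$ be a symmetric traceless endomorphism of the normal plane. There is a unique symmetric matrix $S(\ell)$ such that $S\mathbf t=(w\mathbf t)'$ and whose block on the normal plane is $\Sigma-\frac12w'I$. It has trace zero. Set
\[
A\xi=S\xi+\tfrac{\lambda}{2}\,w\mathbf t\times\xi .
\]
The field $w\mathbf t+Ay$ has derivative $A$ along $\gamma$. So it satisfies~\eqref{eq:beltrami} and has divergence zero at the points of $\gamma$. Conversely, if $\gamma$ is a streamline of a Beltrami field $v$, then $Dv$ has this form along $\gamma$, with $w=|v|$ and some $\Sigma=\Sigma_v$.

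\begin{lem}[Approximate solutions along a curve]\label{lem:jets}
For any smooth $w>0$ and $\Sigma$, there is a smooth field $V$ near $\gamma$ such that
\[
V=w\mathbf t+Ay+O(|y|^2)\qquad\text{and}\qquad\curl V-\lambda V=O(|y|^{10}).
\]
Suppose that, near its ends, $\gamma$ is a streamline of a Beltrami field $v$ and $(w,\Sigma)=(|v|,\Sigma_v)$. Then we can take $V=v$ near the ends. If the data depend smoothly on a parameter in a square, then so does $V$.
\end{lem}

\begin{proof}
Start with $V=w\mathbf t+Ay$. Near the ends, interpolate between this field and $v$ by a cut-off function of $\ell$. This does not change the first-order Taylor expansion along $\gamma$. Thus $e=\curl V-\lambda V$ and $d=\dv V$ are both $O(|y|^m)$ with $m=1$. We show how to increase $m$ by one.

Use a positively oriented orthonormal frame $(\mathbf n_1,\mathbf n_2,\mathbf t)$ along $\gamma$, and the corresponding coordinates $(y_1,y_2)$. Let $(e_1,e_2,e_3)$ and $d_0$ be the Taylor terms of $e$ and $d$ of degree $m$ in $y$. Since $\dv e=-\lambda d=O(|y|^m)$, we have
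\[
\partial_1e_1+\partial_2e_2=0 .
\]
Let $Z=(Z_1,Z_2,Z_3)$ be homogeneous of degree $m+1$ in $y$, with coefficients depending on $\ell$. Up to terms that are $O(|y|^{m+1})$,
\[
\curl Z-\lambda Z=(\partial_2Z_3,\,-\partial_1Z_3,\,\partial_1Z_2-\partial_2Z_1),
\qquad
\dv Z=\partial_1Z_1+\partial_2Z_2 .
\]
We want these expressions to equal $-(e_1,e_2,e_3)$ and $-d_0$. The equations for $Z_3$ are solvable because $\partial_1e_1+\partial_2e_2=0$. The other two combine to
\[
(\partial_1+i\partial_2)(Z_1-iZ_2)=-d_0+ie_3,
\]
which has a homogeneous polynomial solution.

Choose the solutions by fixed linear maps between spaces of polynomials. Then $Z$ is smooth in $\ell$ and in the parameter, and vanishes where $V=v$. Replacing $V$ by $V+Z$ increases $m$, and does not affect the terms of degree at most one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pipes}]
Fix a small $\kappa>0$, and then $\theta>0$ with
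\begin{equation}\label{eq:theta}
(1+\theta)(1-\kappa)^2<1-2\theta .
\end{equation}

\emph{Step 1: squares.} Let $\alpha$ be a local parametrisation of a part of $\partial K$ to which $v$ is transversal. For $\xi\in\R^2$, let $(D\alpha\,\xi)^\perp$ be the component of $D\alpha\,\xi$ orthogonal to $v$. The determinant of the quadratic form $\xi\mapsto|v|\,|(D\alpha\,\xi)^\perp|^2$ is the square of the density of the flux. So near each transversal point we can choose $\alpha$ such that it carries Lebesgue measure to $\nu_v$, the frame $(\partial_1\alpha,\partial_2\alpha,v)$ is positively oriented, and
\begin{equation}\label{eq:round}
(1-\theta)|\xi|^2\leq|v|\,|(D\alpha\,\xi)^\perp|^2\leq(1+\theta)|\xi|^2 .
\end{equation}

Use finitely many such charts and a fine grid in each. In this way we approximate each $A_i^\pm$, up to a symmetric difference of flux less than $\kappa$, by a finite union of images of a single closed square $P$. We take all these images to be disjoint, and to lie in $U$ when $A_i^\pm$ does. Since $\nu_v(A_i^+)=\nu_v(A_i^-)$, we may use equally many for $A_i^+$ and for $A_i^-$, and pair them off.

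\emph{Step 2: handles.} For each pair $\alpha^+,\alpha^-\colon P\to\partial K$, choose a smooth embedding
\[
\Theta\colon P\times[-\delta_0,1+\delta_0]\to\R^3
\]
such that $\Theta(P\times(0,1))\cap K=\emptyset$ and
\[
\Theta(p,t)=\varphi_v^t(\alpha^+(p)),\qquad\Theta(p,1+t)=\varphi_v^t(\alpha^-(p))\qquad\text{for }|t|\leq\delta_0 .
\]
To obtain $\Theta$, shrink each square towards its centre just beyond the prescribed collar, and join the two small squares by a tubular neighbourhood of an arc. The orientations at the two ends agree by Step~1. Both $\R^3\setminus K$ and $U\setminus K$ are connected open sets in three dimensions. So the embeddings can be given disjoint images, lying in $U$ whenever both ends do. We describe the rest of the construction for one of them.

\emph{Step 3: speeds.} Let $\gamma_p$ be the curve $t\mapsto\Theta(p,t)$. Let $|\xi|_{p,t}$ be the length of the component of $\partial_p\Theta(p,t)\xi$ orthogonal to $\gamma_p$. Take $\delta<\delta_0/2$ small, and choose smooth data $w(p,t)$ and $\Sigma(p,t)$ along $\gamma_p$ as follows.
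\begin{itemize}
\item If $t$ is within $\delta$ of $\{0,1\}$, or outside $[0,1]$, then $(w,\Sigma)=(|v|,\Sigma_v)$.
\item If $t$ is within $2\delta$ of $\{0,1\}$, then $w\geq|v|$ and $\|\Sigma\|\leq\|\Sigma_v\|$.
\item If $2\delta\leq t\leq1-2\delta$, then $\Sigma=0$ and $w$ exceeds a large constant $w_0$.
\end{itemize}
By~\eqref{eq:round}, if $\delta$ is small and $w_0$ is then large, we have
\begin{equation}\label{eq:spacing}
w(p,t)\,|\xi|_{p,t}^2\geq(1-2\theta)|\xi|^2\quad\text{for all }p,\ \xi\text{ and }t\in[0,1].
\end{equation}
We can also ensure that the travel time $\int\mathrm{d}\ell/w$ from $t=0$ to $t=1$ is less than $\eps/2$. At most $4\delta$ of this time is spent where $\Sigma\neq0$. So by~\eqref{eq:theta} we may assume that
\begin{equation}\label{eq:Lambda}
\Lambda(1+\theta)(1-\kappa)^2<1-2\theta,\qquad\text{where }\Lambda=\exp\bigl(10\,\delta\max\|\Sigma_v\|\bigr).
\end{equation}

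Lemma~\ref{lem:jets} provides fields $V_p$ near $\gamma_p$, depending smoothly on $p\in P$ and equal to $v$ near both ends. Everything chosen so far is now fixed. Implied constants below are independent of $p$ and of the scale $s$.

\emph{Step 4: pipes.} Fix finitely many disjoint closed discs in the open unit square, of total area greater than $1-\kappa$. Divide $P$ into equal squares of small side $s$, and place a scaled copy of this pattern in each. The resulting discs $\mathbb D$ have radii comparable to $s$, and their mutual distances are at least a constant multiple of $s$. We call the sets $\Theta(\mathbb D\times[0,1])$ \emph{pipes}.

Let $L$ be the union of $K$ and all pipes, from all handles. Its complement is connected. Indeed, a path in $\R^3\setminus K$ between two points outside $L$ can be moved off the axes of the pipes, and then pushed radially out of them.

For a small constant $c_0>0$, the $c_0s$-neighbourhoods of the pipes are disjoint. Define $W=V_p$ on the neighbourhood of the pipe whose disc has centre $p$, and $W=v$ on the $c_0s$-neighbourhood of $K$. For small $s$, these definitions agree on overlaps. By Lemma~\ref{lem:jets}, the $C^5$ norm of $\curl W-\lambda W$ is $O(s^5)$. So Lemma~\ref{lem:correct} yields a Beltrami field $u$ on $\R^3$ with
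\begin{equation}\label{eq:close}
\|u-W\|_{C^1(L)}=O(s^2).
\end{equation}
In particular, $\|u-v\|_{C^1(K)}<\eps$ for small $s$.

\emph{Step 5: streamlines stay in their pipes.} Consider the pipe over the disc with centre $p$ and radius $a$. Follow the streamline of $u$ that starts at $\alpha^+(p+\xi_0)$, where $|\xi_0|\leq(1-\kappa)a$. While it is in the pipe, write it both as $\gamma_p(\ell)+y$ and as $\Theta(p+\xi,t)$, and set $q=w(\ell)|y|^2$. Then $|y|=O(s)$ and
\begin{equation}\label{eq:q}
q=w(p,t)\,|\xi|_{p,t}^2+O(s^3).
\end{equation}

Let a dot denote the derivative along the streamline. By~\eqref{eq:close} and the definition of $A$, we have $\dot\ell=w+O(s)$ and
\[
(|y|^2)^{\textstyle\cdot}=2y\cdot u=2y\cdot\Sigma y-w'|y|^2+O(s^3).
\]
The terms involving $w'$ cancel in $\dot q$, leaving
\[
\dot q=2w\,y\cdot\Sigma y+O(s^3)\leq2\|\Sigma\|\,q+O(s^3).
\]

For small $s$, the coordinate $t$ increases along the streamline. The total time in the pipe is less than $\eps$, and at most $5\delta$ of it is spent where $\Sigma\neq0$. Gronwall's inequality, with~\eqref{eq:round}, \eqref{eq:spacing} and~\eqref{eq:q}, now gives
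\[
(1-2\theta)|\xi|^2\leq\Lambda(1+\theta)(1-\kappa)^2a^2+O(s^3).
\]
Since $a$ is comparable to $s$, it follows from~\eqref{eq:Lambda} that $|\xi|<a$ when $s$ is small. So the streamline cannot reach the side of the pipe. It first returns to $K$ at $t=1$, transversally, at a point of $\alpha^-(P)$.

The initial points just considered make up a proportion at least $(1-\kappa)^3$ of the flux of each square. The return map is injective and preserves $\nu_u$, whose density on $\partial K$ differs from that of $\nu_v$ by $O(s^2)$. By Step~1, the points of $A_i^+$ that are not taken to $A_i^-$ in this way have flux at most
\[
3\kappa\,\nu_v(\partial K)+2\kappa+O(s^2).
\]
This is less than $\eps$ if $\kappa$, and then $s$, is sufficiently small.
\end{proof}

\end{document}
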